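\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\GG}{\mathbb{G}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem*{Definition}{Definition}
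\newtheorem*{Examples}{Examples}

\begin{document}

\title[Growth of tilting modules]{Generic $\pi$-Points and the Growth of Tilting Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use exact sequences that split along a $\pi$-point to obtain lower bounds for the dimensions of indecomposable summands of tensor powers. In every positive characteristic, the dimensions of the indecomposable tilting modules of a simply connected semisimple group turn out to be polynomially bounded only if the group is a product of copies of $\SL(2)$. In particular, the decomposition numbers of the symmetric groups for partitions with at most three parts admit no polynomial bound. The same method disproves Benson's conjecture on the quasi-polynomial growth of odd-dimensional modules of finite $2$-groups.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}
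Let $G$ be a simply connected semisimple algebraic group over an algebraically closed field $k$ of characteristic $p>0$. Each dominant weight $\lambda$ is the highest weight of a unique indecomposable tilting module $T(\lambda)$, see \cite{Do}. For $G=\SL(d)$, the characters of these modules encode the decomposition numbers of the symmetric groups for partitions with at most $d$ parts \cite{Do,Er}. Riche and Williamson \cite{RW} have expressed tilting characters in terms of $p$-Kazhdan-Lusztig polynomials, but their formula does not readily reveal how large $T(\lambda)$ is.

The dimensions of the Weyl modules are polynomial in $\lambda$, and those of the tilting modules of $\SL(2)$ are bounded by a polynomial. Whether such a bound exists for larger groups is the problem addressed in this article. For $\SL(3)$, the billiards conjecture of Lusztig and Williamson \cite{LW}, later amended by Jensen \cite{Je}, predicts exponential growth. To our knowledge, however, a polynomial bound has not been ruled out for any single pair $(G,p)$. (The torsion explosion of \cite{Wi} concerns groups of increasing rank.) We settle the question of polynomial growth for all $G$ and all $p$. Let $b_p(\ell)$ be the number of partitions of $\ell$ into powers of $p$. Unless $G$ is a product of copies of $\SL(2)$, there is a fundamental weight $\omega$ such that
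\[ \dim_k T(n\omega) \ \ge\ b_p(\lfloor n/2p\rfloor) \ \ge\ n^{(\frac12-o(1))\log_p n}.\]
This bound is not exponential, and we make no assertion about the stronger prediction of \cite{LW}.

Our method involves local splitting, which also appears in Farnsteiner's article \cite{Fa}. He shows that almost split sequences usually split upon pull-back along the $\pi$-points of Friedlander and Pevtsova \cite{FP}. The multiplicities of Jordan blocks then become additive functions, so that a computation at one vertex governs an infinite Auslander-Reiten component. We consider a different infinite family. An invariant vector $v$ of a module $M$ defines a chain of embeddings
\[ k \lra M \lra M^{\otimes 2} \lra M^{\otimes 3} \lra \cdots .\]
In Section \ref{S:LSV} we show that all of them split along a generic $\pi$-point as soon as the first one does.

Section \ref{S:CLB} converts local splitting into an estimate. A split vector is not annihilated by any polynomial in the degree two generators of the cohomology of the additive group. On the other hand, Kempf's vanishing theorem forces the resulting classes to be represented by vectors of the module itself, provided that it has a good filtration. Counting monomials leads to the function $b_p$. Partitions into powers of $p$ are familiar from the cohomology of $\SL(2)$, where they have been used to exhibit large extension groups \cite{St,EHP}; here they bound the dimension of a module. The results on tilting modules and decomposition numbers follow in Section \ref{S:TM}.

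Section \ref{S:MOD} turns to a finite $2$-group in characteristic $2$. Benson \cite{Be} has conjectured that each tensor power $M^{\otimes n}$ of an odd-dimensional indecomposable module has exactly one odd-dimensional indecomposable summand $M_n$, and moreover that $n \mapsto \dim_k M_n$ is a quasi-polynomial. Cao and Vashaw \cite{CV} have verified the latter conjecture for certain monomial modules. We construct a module of $(\ZZ/(2))^4$ for which the summands $M_n$ are unique, but grow faster than any polynomial. The final section contains some examples.

\section{Locally Split Vectors}\label{S:LSV}
All modules under consideration are finite-dimensional, and we refer to \cite{Ja} for the representation theory of group schemes. Given an extension field $K$ of $k$, we write $M_K := M\otimes_kK$ and let $\fA_{p,K}=K[t]$ be the truncated polynomial ring with $t^p=0$. Its indecomposable module of dimension $i$ is denoted $[i]$.

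In this section, $\cA$ is a finite group scheme whose group algebra has the form
\[ k\cA \cong k[X_1,\ldots,X_s]/(X_1^p,\ldots,X_s^p), \qquad s \ge 1.\]
We fix a basis $a_1,\ldots,a_q$ of the augmentation ideal $J=\Rad(k\cA)$. Let $K := k(c_1,\ldots,c_q)$ be a rational function field, and put
\[ u := \sum_{i=1}^q c_ia_i \in K\cA.\]
As $u^p=0$ and $u \notin J_K^2$, the map $\alpha_K : \fA_{p,K} \lra K\cA,\ t \mapsto u$ is a $\pi$-point in the sense of \cite{FP}. We call it the {\it generic $\pi$-point} of $\cA$. As in \cite[\S2]{Fa}, we let $\alpha_{K,i}(M)$ be the multiplicity of $[i]$ in the pull-back $\alpha_K^\ast(M_K)$. The functions $\alpha_{K,i}$ are additive on those exact sequences that split along $\alpha_K$.

\begin{Definition} Let $M$ be an $\cA$-module. An invariant vector $v \in M^\cA$ is {\it $\alpha_K$-split} if $v \ne 0$ and the sequence
\[ (0) \lra kv \lra M \lra M/kv \lra (0)\]
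splits upon pull-back along $\alpha_K$. \end{Definition}

\begin{Lemma}\label{LSV1} Let $v \in M^\cA$. Then the following statements hold:

{\rm (1)} \ The vector $v$ is $\alpha_K$-split if and only if $v \notin uM_K$.

{\rm (2)} \ If $M=N\oplus N'$, then $v$ is $\alpha_K$-split if and only if at least one of its two components is $\alpha_K$-split. \end{Lemma}

\begin{proof} A splitting is a linear form $\psi : M_K \lra K$ with $\psi(uM_K)=(0)$ and $\psi(v)=1$. This gives (1), and (2) follows from (1). \end{proof}

Since $\alpha_K$ is usually not a homomorphism of Hopf algebras, its pull-back functor need not respect tensor products. The next result can be deduced from the tensor product formula for generic Jordan types of Friedlander, Pevtsova and Suslin \cite[\S4]{FPS}, together with the fact, used in \cite[\S2]{Fa}, that additivity of Jordan types implies splitting. We give a direct proof.

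\begin{Proposition}\label{LSV2} Suppose that $v \in M^\cA$ is $\alpha_K$-split. For every $\cA$-module $N$, the exact sequence
\[ (0) \lra N \stackrel{v\otimes -}{\lra} M\otimes_kN \lra (M/kv)\otimes_kN \lra (0)\]
splits upon pull-back along $\alpha_K$. \end{Proposition}

\begin{proof} Let $\Delta$ and $\varepsilon$ be the comultiplication and the counit of $K\cA$. We write
\[ \Delta(u) = 1\otimes d_0 + \sum_{i=1}^q a_i\otimes d_i, \qquad d_i \in K\cA.\]
Applying $\varepsilon\otimes\id$ and $\id\otimes\,\varepsilon$, we obtain $d_0=u$ and $\varepsilon(d_i)=c_i$ for $i\ge 1$. The algebra $K\cA$ is commutative and local. Hence the homomorphism $k[c_1,\ldots,c_q] \lra K\cA$ given by $c_i \mapsto d_i$ sends non-zero polynomials to units, and it extends to a homomorphism $\sigma : K \lra K\cA$ of $k$-algebras.

Choose a linear form $\psi : M_K \lra K$ with $\psi(uM_K)=(0)$ and $\psi(v)=1$. Identifying $(M\otimes_kN)_K$ with $M\otimes_kN_K$, we define a $K$-linear map
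\[ \Psi : M\otimes_kN_K \lra N_K \ \ ; \ \ m\otimes n \mapsto \sigma(\psi(m))\,n.\]
For $m \in M$ and $n \in N_K$, we have
\begin{align*}
\Psi(u(m\otimes n)) &= \sigma(\psi(m))\,un + \sum_{i=1}^q \sigma(\psi(a_im))\,d_in\\
&= u\,\Psi(m\otimes n) + \sigma\Big(\sum_{i=1}^q c_i\psi(a_im)\Big)n.
\end{align*}
The last term equals $\sigma(\psi(um))n=0$, so that $\Psi$ is $\fA_{p,K}$-linear. Since $\Psi(v\otimes n)=n$, it is the required retraction. \end{proof}

\begin{Corollary}\label{LSV3} Suppose that $v \in M^\cA$ is $\alpha_K$-split, and let $n\ge 1$.

{\rm (1)} \ The vector $v^{\otimes n} \in M^{\otimes n}$ is $\alpha_K$-split.

{\rm (2)} \ Assume in addition that $\alpha_K^\ast(M_K) \cong [1]\oplus m[p]$ for some $m \ge 0$. If $M^{\otimes n}=N\oplus N'$ and $p \nmid \dim_kN$, then the component of $v^{\otimes n}$ in $N$ is $\alpha_K$-split. \end{Corollary}

\begin{proof} (1) By Proposition \ref{LSV2}, each of the maps $v\otimes- : M^{\otimes j} \lra M^{\otimes (j+1)}$ splits along $\alpha_K$. Hence so does their composite.

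(2) The module $M/kv$ is projective along $\alpha_K$. Since the $\Pi$-support of a tensor product is the intersection of the supports of its factors \cite[(3.2)]{FP}, so is $(M/kv)\otimes_kM^{\otimes j}$. Proposition \ref{LSV2} therefore yields
\[ \alpha_{K,i}(M^{\otimes(j+1)}) = \alpha_{K,i}(M^{\otimes j}), \qquad 1\le i\le p-1,\]
whence $\alpha_{K,i}(N)+\alpha_{K,i}(N')=\delta_{i,1}$ for these $i$. As $p \nmid \dim_kN$, the module $\alpha_K^\ast(N_K)$ is not free, and thus $\alpha_K^\ast(N'_K)$ is free. Every invariant vector of $N'$ then lies in $uN'_K$. The assertion now follows from (1) and Lemma \ref{LSV1}. \end{proof}

\section{Cohomological Lower Bounds}\label{S:CLB}
Given $\ell,d \in \NN_0$, we let $b_p(\ell,d)$ be the number of sequences $(n_0,n_1,\ldots)$ of non-negative integers with
\[ \sum_{j\ge 0} n_jp^j=\ell \quad \text{and} \quad \sum_{j\ge 0}n_j=d,\]
so that $b_p(\ell)=\sum_{d=0}^{\ell} b_p(\ell,d)$. The growth of $b_p$ was determined by Mahler \cite{Mah}. The following elementary estimate suffices for our purposes.

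\begin{Lemma}\label{CLB1} If $r\ge 1$ and $rp^r\le \ell$, then $b_p(\ell)\ge p^{r(r-1)/2}$. In particular, $b_p(\ell) \ge \ell^{(\frac12-o(1))\log_p\ell}$ as $\ell \to \infty$. \end{Lemma}

\begin{proof} Any choice of $n_1,\ldots,n_r$ with $0\le n_j\le p^{r-j}$ satisfies $\sum_{j=1}^r n_jp^j\le \ell$, and can be completed by a suitable $n_0$. The largest admissible $r$ is asymptotic to $\log_p\ell$. \end{proof}

Let $U \subseteq \SL(2)$ be the group of upper unitriangular matrices, $S$ the diagonal torus, and $B=S\ltimes U$. We identify the weights of $S$ with integers, the root of $U$ being $2$, and write $N_m$ for the weight spaces of an $S$-module $N$. For $m\ge 0$, the induced module and the Weyl module of highest weight $m$ are denoted $\nabla(m)$ and $\Delta(m)$.

We fix a group scheme $Z$ with an action of $S$, of one of the following two kinds:
\begin{itemize}
\item $Z=\GG_{a(1)}$, with $S$ acting via a weight $e\ge 0$;
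\item $Z=\ZZ/(p)$, with $S$ acting trivially, in which case we put $e:=0$.
\end{itemize}
In both cases $kZ=k[z]/(z^p)$, where $z$ lies in the augmentation ideal and has weight $e$. We set $A:=U\times Z$ and $A_r := U_r\times Z$, with $U_r$ being the $r$-th Frobenius kernel of $U$. Then
\[ kA_r = k[y_0,\ldots,y_{r-1},z]/(y_0^p,\ldots,y_{r-1}^p,z^p).\]
Here $y_j$ is the $p^j$-th divided power of the root vector, and has weight $2p^j$. Section \ref{S:LSV} thus applies to $A_r$, and we take the non-constant monomials as a basis of $J$.

\begin{Definition} An $(S\ltimes A)$-module $N$ is {\it good} if $N|_B$ is the restriction of an $\SL(2)$-module with a good filtration. A vector $v \in N^A$ is {\it generically split} if, for every $r\ge 1$, it is split with respect to the generic $\pi$-point of $A_r$. \end{Definition}

We shall compare an upper and a lower bound for the weight spaces of $\HH^\ast(A,N)$.

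\begin{Lemma}\label{CLB2} Let $N$ be a good module. Given $m\ge -1$ and $d \ge 0$, we have
\[ \dim_k \HH^{2d}(A,N)_m \le \dim_k N_{m+epd}.\]
\end{Lemma}

\begin{proof} We first show that
\[ (\ast) \qquad \HH^i(U,N)_m=(0) \qquad \text{for all } i>0,\ m\ge -1.\]
The left-hand side is $\HH^i(B,N\otimes_kk_{-m})$. For $m\ge -1$, the higher derived functors of $\ind_B^{\SL(2)}$ vanish on $k_{-m}$, and $\ind_B^{\SL(2)}k_{-m}$ is $\nabla(m)$ for $m\ge 0$ and $(0)$ for $m=-1$, see \cite[(II.4.5),(II.5.4)]{Ja}. By the tensor identity, our group is therefore zero for $m=-1$, and for $m\ge 0$ it is isomorphic to
\[ \HH^i(\SL(2),N\otimes_k\nabla(m)) \cong \Ext^i_{\SL(2)}(\Delta(m),N).\]
This vanishes for $i>0$ because $N$ has a good filtration \cite[(II.4.13)]{Ja}.

The trivial $Z$-module has an $S$-equivariant free resolution of rank one in each degree, whose differentials are alternately given by $z$ and $z^{p-1}$. Its $j$-th term is generated in weight $ew_j$, where $w_{2d}=pd$ and $w_{2d+1}=pd+1$. Hence, for any rational $(S\ltimes Z)$-module $Q$, the space $\HH^j(Z,Q)_m$ is a subquotient of $Q_{m+ew_j}$.

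Now consider the Lyndon-Hochschild-Serre spectral sequence
\[ E_2^{j,i}=\HH^j(Z,\HH^i(U,N))_m \ \Longrightarrow\ \HH^{i+j}(A,N)_m.\]
Since $m+ew_j\ge -1$, it follows from ($\ast$) that $E_2^{j,i}=(0)$ for $i>0$. Consequently, $\HH^{2d}(A,N)_m \cong \HH^{2d}(Z,N^U)_m$ is a subquotient of $N_{m+epd}$. \end{proof}

\begin{Lemma}\label{CLB3} Let $N$ be an $(S\ltimes A)$-module containing a generically split vector $v$ of weight $w$. Given $\ell,d\ge 0$, we have
\[ \dim_k\HH^{2d}(A,N)_{w-2p\ell} \ge b_p(\ell,d).\]
\end{Lemma}

\begin{proof} Choose $r\ge 1$ with $p^r>\ell$. Let $\chi$ be a generator of $\Ext^2_{\fA_{p,k}}(k,k)$, and recall that $\chi$ is not nilpotent. For $0\le j<r$, let $\bar{x}_j \in \HH^2(U_r,k)$ be the pull-back of $\chi$ along the algebra homomorphism $kU_r \lra \fA_{p,k}$ that sends $y_j$ to $t$ and annihilates the other $y_i$. This class has weight $-2p^{j+1}$. The restriction map $\HH^2(U,k) \lra \HH^2(U_r,k)$ is surjective, see \cite[(4.1)]{CPSK} or \cite[(I.4.27)]{Ja}. We may thus lift $\bar{x}_j$ to a class $x_j \in \HH^2(U,k)$ of the same weight, which we inflate to $A$.

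Let $\alpha_K$ be the generic $\pi$-point of $A_r$, and let $c_j$ denote the coefficient of $y_j$ in $u$. The composite of $\alpha_K$ with the $j$-th projection $KA_r \lra KU_r \lra \fA_{p,K}$ is an automorphism of $\fA_{p,K}$ of the form $t \mapsto c_jt+(\text{higher terms})$. The space $\Ext^2_{\fA_{p,K}}(K,K)$ is dual to the quotient $(t^p)/(t^{p+1})$ of ideals of $K[[t]]$, so this automorphism acts on it by $c_j^p$. Hence $x_j$ pulls back to $c_j^p\chi$.

Let $f\ne 0$ be a homogeneous polynomial of degree $d$ in $r$ variables over $k$. Restriction to $A_r$, followed by pull-back along $\alpha_K$, is compatible with Yoneda products. It therefore sends $f(x_0,\ldots,x_{r-1})\cdot v \in \HH^{2d}(A,N)$ to
\[ f(c_0^p,\ldots,c_{r-1}^p)\,\chi^d\cdot v \in \Ext^{2d}_{\fA_{p,K}}(K,\alpha_K^\ast(N_K)).\]
The scalar is not zero, as the $c_j$ are algebraically independent. Moreover, $\chi^d\cdot v\ne 0$, since $Kv$ is a direct summand of $\alpha_K^\ast(N_K)$. Thus, the classes
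\[ x_0^{n_0}\cdots x_{r-1}^{n_{r-1}}\cdot v \qquad \text{with} \quad \sum_j n_j=d, \quad \sum_j n_jp^j=\ell\]
are linearly independent. There are $b_p(\ell,d)$ of them, and each has weight $w-2p\ell$. \end{proof}

\begin{Theorem}\label{CLB4} Let $N$ be a good module containing a generically split vector of weight $w$, and let $\ell\ge 1$ be such that $2p\ell\le w+1$. Then the following statements hold:

{\rm (1)} \ We have $\dim_kN_{w-2p\ell+epd}\ge b_p(\ell,d)$ for every $d\ge 0$.

{\rm (2)} \ We have $\dim_kN\ge b_p(\ell)/\ell$.

{\rm (3)} \ If $e>0$, then $\dim_kN\ge b_p(\ell)$. \end{Theorem}

\begin{proof} Part (1) follows by combining Lemma \ref{CLB3} with Lemma \ref{CLB2} for $m=w-2p\ell$. As $b_p(\ell)=\sum_{d=1}^\ell b_p(\ell,d)$, this implies (2). If $e>0$, the weights occurring in (1) are pairwise distinct, which gives (3). \end{proof}

\section{Tilting Modules}\label{S:TM}
Throughout this section, $G$ is a simply connected semisimple group with a fixed maximal torus and Weyl group $W$. A $G$-module is {\it tilting} if it has both a good filtration and a Weyl filtration. We shall use the following facts, see \cite{Do,Mat} and \cite[(II.4),(II.E)]{Ja}:
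\begin{itemize}
\item Tensor products and direct summands of tilting modules are tilting.
\item The restriction of a tilting module to a Levi subgroup, or to the derived group of a Levi subgroup, is tilting. This applies in particular to the subgroup $G_\beta\cong \SL(2)$ associated to a root $\beta$.
\item The weight $\lambda$ has multiplicity one in $T(\lambda)$, and all weights of $T(\lambda)$ are $\le\lambda$. If $\lambda$ is a maximal weight of a tilting module, then $T(\lambda)$ is a direct summand of it.
\end{itemize}

\subsection{Groups of rank two}
Suppose that $G$ has type $A_2$, $C_2$ or $G_2$. For $A_2$ and $G_2$ we use weights $\epsilon_1,\epsilon_2,\epsilon_3$ with sum zero. The roots are the $\epsilon_i-\epsilon_j$, together with the $\pm\epsilon_i$ in type $G_2$. For $C_2$, the roots are $\pm2\epsilon_1,\ \pm 2\epsilon_2$ and $\pm\epsilon_1\pm\epsilon_2$. We choose roots $\beta,\gamma$ and a weight $\nu$ as follows:
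\[
\begin{array}{c|ccc|cc}
 & \beta & \gamma & \nu & \nu-\beta & \nu-\gamma\\ \hline
A_2,\ G_2 & \epsilon_2-\epsilon_3 & \epsilon_1-\epsilon_3 & \epsilon_2 & \epsilon_3 & -2\epsilon_1\\
C_2 & 2\epsilon_1 & \epsilon_1+\epsilon_2 & \epsilon_1-\epsilon_2 & -\gamma & -2\epsilon_2
\end{array}
\]
The dominant conjugate $\omega$ of $\nu$ is a fundamental weight. It is either minuscule or the dominant short root, so the weights of $M:=T(\omega)$ belong to $W\omega\cup\{0\}$. Inspection of the table shows:
\begin{enumerate}
\item[(a)] $\beta$ is long, $\langle\gamma,\beta^\vee\rangle=\langle\nu,\beta^\vee\rangle=1$, and $|\langle\eta,\beta^\vee\rangle|\le 1$ for all weights $\eta$ of $M$.
\item[(b)] $\nu-\gamma$ is not a weight of $M$.
\item[(c)] $\langle\nu-\beta,\gamma^\vee\rangle$ is negative, and it is the smallest value of $\gamma^\vee$ on the weights of $M$.
\end{enumerate}
Given $i,j\ge 1$, we have $\langle i\beta+j\gamma,\beta^\vee\rangle\ge 3$. As $\beta$ is long, $i\beta+j\gamma$ is not a root, so the root subgroups $U_\beta$ and $U_\gamma$ commute. We are thus in the situation of Section \ref{S:CLB}, with
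\[ \SL(2)=G_\beta, \qquad U=U_\beta, \qquad S=\beta^\vee(\GG_m), \qquad Z=(U_\gamma)_1, \qquad e=1.\]
Every tilting module of $G$ is a good $(S\ltimes A)$-module.

\begin{Lemma}\label{TM1} A non-zero vector $v \in M$ of weight $\nu$ is $A$-invariant and generically split. \end{Lemma}

\begin{proof} By (a), the decomposition of $M$ under $S$ is $M=M_{-1}\oplus M_0\oplus M_1$, with $v \in M_1$. Since $U$ and $Z$ raise $S$-weights, $v$ is $A$-invariant.

Let $r\ge 1$. The monomials of $kA_r$ of $S$-weight $\ge 3$ annihilate $M$. Hence the element $u$ defining the generic $\pi$-point acts on $M_K$ as
\[ cz+c'y_0+c''z^2 \qquad \text{with} \ c,c',c'' \in K,\ c\ne 0.\]
Suppose that $v=um$, and write $m=m_{-1}+m_0+m_1$. Comparing components of $S$-weight $0$, we obtain $zm_{-1}=0$. The components of $S$-weight $1$ then give
\[ v=czm_0+c'y_0m_{-1}.\]
In view of (b), the vector $zm_0$ has no component of weight $\nu$. Consequently, $m_{-1}$ has a component $m'\ne 0$ of weight $\nu-\beta$. As $z$ is a root vector, $zm_{-1}=0$ implies $zm'=0$.

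Let $-h:=\langle\nu-\beta,\gamma^\vee\rangle$. By (c), $h\ge 1$ is the largest weight of the $G_\gamma$-module $M$, which has a Weyl filtration. Its weight spaces for $\pm h$ are therefore contained in a submodule that is a direct sum of copies of $\Delta(h)$. The root vector $z$ does not annihilate the lowest weight vector of $\Delta(h)$. Hence $zm'\ne 0$, a contradiction. Lemma \ref{LSV1} now yields the assertion. \end{proof}

\subsection{The growth of dimensions}

\begin{Theorem}\label{TM2} Suppose that $G$ is not a product of copies of $\SL(2)$. Then there exists a fundamental weight $\omega$ such that
\[ \dim_kT(n\omega)\ge b_p(\lfloor n/2p\rfloor) \qquad \text{for all } n\ge 1.\]
For $G=\SL(3)$, one may take the highest weight $\omega_1$ of the natural module. \end{Theorem}

\begin{proof} We may assume that $n\ge 2p$. First let $G$ be simple of rank two, and let $\omega$, $M$ and $v$ be as above. The tilting module $M^{\otimes n}$ has highest weight $n\omega$, with multiplicity one, so that $M^{\otimes n}=T(n\omega)\oplus N'$. The conjugate weight $n\nu$ also has multiplicity one, and it occurs in $T(n\omega)$. Hence $v^{\otimes n} \in T(n\omega)$.

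By Lemma \ref{TM1}, Corollary \ref{LSV3}(1) and Lemma \ref{LSV1}(2), $v^{\otimes n}$ is a generically split vector of the good module $T(n\omega)$. Its $S$-weight is $n$. Theorem \ref{CLB4}(3), applied with $\ell=\lfloor n/2p\rfloor$, gives the result.

In general, the Dynkin diagram of $G$ has two adjacent vertices. Let $L$ be the corresponding Levi subgroup. Its derived group $L'$ is simply connected of type $A_2$, $C_2$ or $G_2$. The fundamental weight $\omega'$ of $L'$ chosen above is the restriction of a fundamental weight $\omega$ of $G$. The weight spaces of $T(n\omega)$ whose weights are congruent to $n\omega$ modulo the root lattice of $L$ form an $L$-direct summand. This is a tilting module for $L'$ of highest weight $n\omega'$, so it contains $T_{L'}(n\omega')$ as a direct summand. The first part of the proof now applies. \end{proof}

We write $(T(\lambda)\!:\!\nabla(\mu))$ for the multiplicities in a good filtration, and $|\lambda|$ for the sum of the coefficients of $\lambda$ with respect to the fundamental weights.

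\begin{Corollary}\label{TM3} The following statements are equivalent:

{\rm (1)} \ The dimensions $\dim_kT(\lambda)$ are bounded by a polynomial in $|\lambda|$.

{\rm (2)} \ The multiplicities $(T(\lambda)\!:\!\nabla(\mu))$ are bounded by a polynomial in $|\lambda|$.

{\rm (3)} \ The group $G$ is a product of copies of $\SL(2)$. \end{Corollary}

\begin{proof} The number of dominant weights $\mu\le\lambda$ is bounded by a polynomial in $|\lambda|$. By Weyl's formula, so are the dimensions of the corresponding modules $\nabla(\mu)$. Thus, (1) and (2) are equivalent. Theorem \ref{TM2} and Lemma \ref{CLB1} show that (1) implies (3).

If (3) holds, then $T(\lambda)$ is an outer tensor product of tilting modules of $\SL(2)$. For the latter group, $\dim_kT(m)\le 2p$ whenever $m\le 2p-2$, and Donkin's formula \cite[\S2]{Do} states that
\[ T(p-1+a+pm)\cong T(p-1+a)\otimes_kT(m)^{(1)}, \qquad 0\le a\le p-1, \ m \ge 0.\]
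Hence $\dim_kT(m)\le (2p)^r$ for $m<p^r$, and (1) follows. \end{proof}

\subsection{Decomposition numbers}
Given a partition $\mu$ of $n$, we let $S^\mu$ be the Specht module of the symmetric group $\fS_n$ over $k$, and $[S^\mu\!:\!k]$ the multiplicity of the trivial module as one of its composition factors.

\begin{Corollary}\label{TM4} For every $n \ge 1$, there is a partition $\mu$ of $n$ with at most three parts such that
\[ [S^\mu\!:\!k]\ \ge\ \frac{b_p(\lfloor n/2p\rfloor)}{(n+1)^5}.\]
In particular, there is no prime $p$ for which the decomposition numbers of the Specht modules with at most three rows are bounded by a polynomial in $n$. \end{Corollary}

\begin{proof} By work of Donkin \cite{Do} and Erdmann \cite{Er}, the tilting modules of $\GL(3)$ satisfy $(T(\lambda)\!:\!\nabla(\mu))=[S^\mu\!:\!D^\lambda]$ for all partitions $\lambda,\mu$ of $n$ with at most three parts such that $\lambda$ is $p$-regular. The simple module $D^{(n)}$ is trivial, and $T((n))$ restricts to the $\SL(3)$-module $T(n\omega_1)$. Thus,
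\[ \dim_kT(n\omega_1)=\sum_\mu\,[S^\mu\!:\!k]\,\dim_k\nabla(\mu).\]
The sum has at most $(n+1)^2$ terms, and $\dim_k\nabla(\mu)\le (n+1)^3$. Now apply Theorem \ref{TM2}. \end{proof}

\section{Modules of Odd Dimension}\label{S:MOD}
{\it In this section, we assume that $p=2$}. Let $E:=(\ZZ/(2))^3$, and let $Z=\langle g\rangle$ be cyclic of order $2$. The $E$-module $X:=kE/\Rad^2(kE)$ has dimension $4$. It has a simple top and is thus indecomposable. We endow the $E$-module
\[ M:=(X\otimes_kX^\ast)\oplus k\]
with an action of $Z$ by setting $g(\xi,s):=(\xi,s+\tr(\xi))$, where $\tr$ is the evaluation map. This defines an $(E\times Z)$-module of dimension $17$.

Let $V$ be the natural module of $\GL(2)$. The same formula turns
\[ \bar{M}:=(V\otimes_kV^\ast)\oplus k\]
into a $(\GL(2)\times Z)$-module. We first study the tensor powers of $\bar{M}$, and then relate them to those of $M$.

\begin{Lemma}\label{MOD1} Let $n\ge 2$ and $\ell:=\lfloor n/2\rfloor$. Every odd-dimensional direct summand $N$ of the $(\GL(2)\times Z)$-module $\bar{M}^{\otimes n}$ satisfies $\dim_kN\ge b_2(\ell)/\ell$. \end{Lemma}

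\begin{proof} We use the notation of Section \ref{S:CLB}, with $z=g-1$ and $e=0$. The module $N$ is good, because the tensor powers of $V\otimes_kV^\ast$ and their summands have good filtrations.

Identify $V\otimes_kV^\ast$ with the space of $(2\times2)$-matrices $\xi=(\xi_{ij})$, and let $I$ be the identity matrix and $E_{12}$ the upper right matrix unit. The vector $v:=(E_{12},0)$ is $A$-invariant of weight $2$. We have $y_j\bar{M}=(0)$ for $j\ge 2$, and
\begin{gather*}
y_0(\xi,s)=(\xi_{21}I+\tr(\xi)E_{12},\,0),\\
y_1(\xi,s)=(\xi_{21}E_{12},\,0), \qquad z(\xi,s)=(0,\,\tr(\xi)).
\end{gather*}
Any product of two of these operators is zero. For $r\ge 1$, the element $u \in KA_r$ therefore acts as $cz+c_0y_0+c_1y_1$, where $c,c_0\ne 0$ (and $c_1=0$ if $r=1$). Its image is spanned by
\[ (c_0I+c_1E_{12},\,0) \quad \text{and} \quad (c_0E_{12},\,c).\]
This two-dimensional space does not contain $v$. Hence $v$ is $\alpha_K$-split and $\alpha_K^\ast(\bar{M}_K)\cong[1]\oplus2[2]$.

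Fix a complement of $N$ in $\bar{M}^{\otimes n}$. By Corollary \ref{LSV3}(2), the component of $v^{\otimes n}$ in $N$ is generically split. It has weight $2n\ge 4\ell$, so that Theorem \ref{CLB4}(2) applies. \end{proof}

The passage from $M$ to $\bar{M}$ is an instance of the known connection between modules of constant Jordan type and vector bundles, cf.\ \cite{BP}. We include the arguments that are needed here.

The algebra $\HH^\ast(E,k)$ is a polynomial ring in three variables of degree $1$. For an $E$-module $N$, we let $\cH(N)$ be the coherent sheaf on $\PP^2$ associated to the finitely generated graded module $\HH^\ast(E,N)$. Let $F$ be the vector bundle of rank $2$ defined by the Euler sequence
\[ (0) \lra \cO(-1) \lra \cO^3 \lra F \lra (0).\]
The formation of associated bundles is an exact tensor functor $Q\mapsto Q(F)$ from $\GL(2)$-modules to vector bundles on $\PP^2$, with $V(F)=F$.

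\begin{Lemma}\label{MOD2} Let $n\ge 1$. Then the following statements hold:

{\rm (1)} \ For every $E$-module $N$, we have $\rk\cH(N)\le\dim_kN$, and these two numbers have the same parity.

{\rm (2)} \ There is a $Z$-equivariant isomorphism $\cH(M^{\otimes n})\cong\bar{M}^{\otimes n}(F)$.

{\rm (3)} \ The canonical map $\End_{\GL(2)}(\bar{M}^{\otimes n}) \lra \End_\cO(\bar{M}^{\otimes n}(F))$ is an isomorphism of algebras. \end{Lemma}

\begin{proof} (1) An exact sequence $(0)\lra N'\lra N\lra N''\lra(0)$ gives rise to an exact sequence
\[ \cH(N'')(-1) \stackrel{\delta(-1)}{\lra} \cH(N') \lra \cH(N) \lra \cH(N'') \stackrel{\delta}{\lra} \cH(N')(1).\]
Hence $\rk\cH(N)=\rk\cH(N')+\rk\cH(N'')-2\rk\delta$. Since $\cH(k)=\cO$ and $k$ is the only simple $E$-module, the assertion follows by induction on $\dim_kN$.

(2) Cup products define natural maps
\[ \cH(N)\otimes_\cO\cH(N') \lra \cH(N\otimes_kN'),\]
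which are associative, symmetric and compatible with connecting homomorphisms. If $\cH(N)$ is locally free, then the Five Lemma and induction on $\dim_kN'$ show that these maps are isomorphisms. Thus, $\cH$ is a tensor functor on the category of those modules whose sheaves are locally free.

The connecting map of $(0)\lra k^3\lra X\lra k\lra(0)$ is given by a basis of $\HH^1(E,k)$, whence $\cH(X)\cong F$. By considering the dual sequence, we see that $\cH(X^\ast)$ is the kernel of a surjection $\cO^3\lra\cO(1)$, so it is also locally free. As tensor functors preserve duals, we may identify $\cH(X^\ast)$ with $F^\ast$ in such a way that the evaluation maps correspond. Hence $\cH(M)\cong\bar{M}(F)$, compatibly with $g$. Taking tensor powers gives (2).

(3) The $\GL(2)$-module $Q:=\End_k(\bar{M}^{\otimes n})$ is a direct sum of tensor powers of $V\otimes_kV^\ast$. It has a good filtration with factors $\mathrm{Sym}^{2a}(V)\otimes_k\det^{-a}$, $a\ge 0$, and the number of factors with $a=0$ is $\dim_kQ^{\GL(2)}$, see \cite[(II.4.16)]{Ja}. Since $\det F\cong\cO(1)$, the bundle associated to a factor with $a\ge 1$ is $\mathrm{Sym}^{2a}(F)(-a)$. The Euler sequence provides a resolution
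\[ (0) \lra \cO(-a-1)^{m'} \lra \cO(-a)^{m} \lra \mathrm{Sym}^{2a}(F)(-a) \lra (0).\]
As line bundles on $\PP^2$ have no first cohomology, this bundle has no non-zero global sections. Consequently, $\dim_k\HH^0(\PP^2,Q(F))\le\dim_kQ^{\GL(2)}$. The map in (3) is the injection $Q^{\GL(2)}\lra\HH^0(\PP^2,Q(F))$, and is therefore bijective. \end{proof}

\begin{Theorem}\label{MOD3} The following statements hold for the group $E\times Z\cong(\ZZ/(2))^4$:

{\rm (1)} \ For each $n\ge 1$, a decomposition of $M^{\otimes n}$ into indecomposable modules has exactly one summand $M_n$ of odd dimension.

{\rm (2)} \ The module $M_n$ is also the unique odd-dimensional indecomposable summand of $M_1^{\otimes n}$.

{\rm (3)} \ We have $\dim_kM_n\ge b_2(\lfloor n/2\rfloor)/\lfloor n/2\rfloor$ for all $n\ge 2$.

\noindent
In particular, the function $n\mapsto\dim_kM_n$ is not bounded by a polynomial, and Benson's quasi-polynomial conjecture fails for the indecomposable module $M_1$. \end{Theorem}

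\begin{proof} (1) We have $M^{\otimes n}|_E\cong k\oplus(X\otimes_kY)$ for some $E$-module $Y$. According to Benson and Carlson \cite[(2.2)]{BC}, every summand of a tensor product with an even-dimensional indecomposable module has even dimension. Hence $M^{\otimes n}|_E$ has exactly one indecomposable summand of odd dimension, and $M^{\otimes n}$ has at most one. It has at least one, since its dimension is odd.

(2) This holds because $M_1^{\otimes n}$ is an odd-dimensional direct summand of $M^{\otimes n}$.

(3) Let $\pi$ be an idempotent endomorphism of $M^{\otimes n}$ with image $M_n$. By (2) and (3) of Lemma \ref{MOD2}, $\cH(\pi)$ is induced by an idempotent of $\End_{\GL(2)}(\bar{M}^{\otimes n})$ that commutes with $g$. Its image $N$ is a direct summand of the $(\GL(2)\times Z)$-module $\bar{M}^{\otimes n}$, and
\[ \dim_kN=\rk\cH(M_n).\]
By Lemma \ref{MOD2}(1), this number is odd and at most $\dim_kM_n$. Lemma \ref{MOD1} now gives (3), and the final assertion follows from Lemma \ref{CLB1}. \end{proof}

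\begin{Remark} The theorem does not contradict the other conjectures of \cite{Be}, which concern the number and the parity of the summands of tensor products of odd-dimensional modules. \end{Remark}

\section{Examples}
We conclude with two illustrations for $G=\SL(3)$. Let $V=T(\omega_1)$ be the natural module, with standard basis $e_1,e_2,e_3$. The split vector of Lemma \ref{TM1} is $e_2$. Indeed, $u$ annihilates $e_1$ and $e_2$, and it sends $e_3$ to $ce_1+c'e_2$ with $c\ne 0$.

\begin{Examples} (1) The constructions of Section \ref{S:CLB} are equivariant for the full diagonal torus, under which $x_j$ and $z$ have weights $-p^{j+1}\beta$ and $\gamma$. The proof of Theorem \ref{CLB4}(1) therefore shows that, for $1\le d\le\ell$ and $2p\ell\le n+1$, the weight
\[ n\epsilon_2-p\ell\beta+pd\gamma = pd\,\epsilon_1+(n-p\ell)\,\epsilon_2+p(\ell-d)\,\epsilon_3\]
has multiplicity at least $b_p(\ell,d)$ in $T(n\omega_1)$. By Young's rule and the formula used in Corollary \ref{TM4}, this multiplicity is the number of trivial composition factors of the permutation module of $\fS_n$ on the cosets of
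\[ \fS_{pd}\times\fS_{n-p\ell}\times\fS_{p(\ell-d)}.\]
This gives explicit modules for the symmetric groups in which the large multiplicities occur.

(2) The quotient $\nabla(n\omega_1)=\mathrm{Sym}^n(V)$ of $T(n\omega_1)$ is also a good module, and the image $e_2^n$ of $e_2^{\otimes n}$ is an $A$-invariant vector of $S$-weight $n$. Since $\dim_k\mathrm{Sym}^n(V)=\binom{n+2}{2}$, Theorem \ref{CLB4} shows that $e_2^n$ is not generically split for large $n$. Local splitting is thus inherited by tensor powers and by suitable direct summands, but not by symmetric powers. This is the point at which our argument distinguishes tilting modules from induced modules. \end{Examples}

\end{document}
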